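# Packing DP-colorings of triangle-free graphs at the Johansson–Molloy bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bernshteyn proved that triangle-free graphs of maximum degree $\Delta$ are DP-colorable from lists of size $(1+o(1))\Delta/\ln\Delta$. We strengthen this theorem in three ways at once. The degree of the graph can be replaced by the degree of the cover. The cover need only exclude a fixed $K_{1,s,s}$. Finally, the whole cover can be partitioned into colorings. This proves a conjecture of Cambie and Kang and a packing statement proposed by Cambie, Cames van Batenburg, Davies and Kang. We also show that the bound fails when the excluded graph is a large clique, disproving a conjecture of Anderson, Bernshteyn and Dhawan.

## 1. Introduction

All graphs are finite. A *$k$-fold cover* of $G$ is a graph $H$ whose vertex set is partitioned into independent sets $L(x)$, $x\in V(G)$, of size $k$. The edges between $L(x)$ and $L(y)$ must form a matching, which is empty unless $xy\in E(G)$. (This graph is called $H^*$ in [5].) An *$H$-coloring* is an *independent transversal*: an independent set with one vertex in each part. A *packing* is a partition of $V(H)$ into $k$ independent transversals.

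Let $\chi_{DP}(G)$ be the least $k$ such that every $k$-fold cover has a coloring. Let $\chi^\star_{DP}(G)\ge\chi_{DP}(G)$ be the least $k$ such that every $k$-fold cover has a packing. The *color degree* $\Delta(H)$ is at most $\Delta(G)$ and can be far smaller. If $G$ is triangle-free, so is $H$.

### Previous results

Extending work of Johansson [11] and Molloy [13], Bernshteyn [5] proved that
$$\chi_{DP}(G)\le(1+o(1))\,\Delta/\ln\Delta \tag{1}$$
for triangle-free $G$ of maximum degree $\Delta$. Two strengthenings have been sought since.

*Color degree.* Cambie and Kang [7, Conjecture 4] conjectured that if $G$ is triangle-free and $\Delta(H)\le d$, then parts of size $(1+o(1))d/\ln d$ guarantee a coloring. They also suggested a bolder form in which only $H$ is triangle-free. The bound was known for bipartite $G$ [7] and for $K_{s,s}$-free $H$ [2]. For triangle-free $H$, and more generally for $K_{1,s,s}$-free $H$, the best bound I know of is $(4+o(1))d/\ln d$, due to Anderson, Bernshteyn and Dhawan [3]. See [1, 14] for earlier work.

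*Packing.* Cambie, Cames van Batenburg, Davies and Kang [6, Theorem 11] proved $\chi^\star_{DP}(G)\le(1+o(1))\Delta/\ln\Delta$ for bipartite $G$, and proposed that this extends to triangle-free $G$. Zhang [16] recently proved the color-degree version for bipartite $G$. For general triangle-free graphs I know of no earlier packing bound of order $o(\Delta)$.

### New results

**Theorem 1.** For every $\varepsilon>0$ and integer $s\ge1$ there is $k_0$ such that the following holds for all integers $k\ge k_0$ and $\mu\ge1$. Let $H$ be a graph with no $K_{1,s,s}$ subgraph, whose vertex set is partitioned into independent parts of size $k$. Suppose that every vertex has at most $\mu$ neighbors in each part, and that
$$\Delta(H)\le k\ln(k/\mu)-\varepsilon k\ln k .$$
Then $V(H)$ can be partitioned into $k$ independent transversals.

**Corollary 2.** Fix $\varepsilon>0$ and $s\ge 1$, and let $d$ be large. If $k\ge(1+\varepsilon)d/\ln d$, then every $K_{1,s,s}$-free $k$-fold cover $H$ with $\Delta(H)\le d$ has a packing. In particular, every $K_{1,s,s}$-free graph $G$ of maximum degree $\Delta$ satisfies
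$$\chi^\star_{DP}(G)\le(1+o(1))\,\Delta/\ln\Delta .$$

*Proof.* We have $k\ln k\ge(1+\varepsilon-o(1))d$, so Theorem 1 applies with $\mu=1$ and a smaller $\varepsilon$. Two vertices in one part of a cover are nonadjacent and have no common neighbor. Hence a copy of $K_{1,s,s}$ in $H$ projects injectively to a copy in $G$. ∎

The case $s=1$ contains (1) and proves both strengthenings, including the bolder form of the Cambie–Kang conjecture. For the ordinary chromatic number, see also [9, 17], which treat arbitrary 3-colorable excluded graphs. I claim no novelty for that special case.

The leading constant is still $1$. Lowering it would improve the constant in Shearer's independence bound [15], which remains the best known (see [8]). It cannot go below $1/2$ [4].

Anderson, Bernshteyn and Dhawan [3] conjectured that there is an absolute constant $c$ such that, for every fixed $F$, all $F$-free graphs have $\chi\le(c+o(1))\Delta/\ln\Delta$. This is false, so Corollary 2 cannot extend to all excluded graphs.

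**Theorem 3.** For every fixed $r\ge 11$ there are $K_{r+1}$-free graphs $G$ of arbitrarily large maximum degree $\Delta$ with
$$\chi(G)\ge\frac{|V(G)|}{\alpha(G)}\ge\Big(\frac14\ln\frac{r}{4\mathrm e}-o(1)\Big)\frac{\Delta}{\ln\Delta}.$$

### Method

We use a semi-random process with martingale weights, an idea of Johansson [11]. The exponential reweighting follows Martinsson and Steiner [12]. The final use of Hall's theorem follows [6].

In such a process, the logarithm of a surviving weight grows at a rate given by its weighted degree $D$, and it may grow by about $\ln k$ in total. When there are many 4-cycles, $D$ is not concentrated. The new idea is to give each candidate its own *remaining time* $v$, rescaled in each round in proportion to $1/D$. By convexity, this preserves the candidate's expected use while never exceeding its budget. Moreover, $v$ is monotone in the random choices. This lets us keep a reserve of candidates with which to complete the packing exactly.

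## 2. Preliminaries

We use the symmetric Lovász Local Lemma: if each of finitely many events has probability at most $q$ and is mutually independent of all but at most $D\ge1$ others, and $4qD\le1$, then with positive probability none occurs.

**Lemma 4.** Let $F$ be a function of independent Bernoulli variables $X_g$ with $\Pr[X_g=1]\le p_g$. Suppose that switching $X_g$ always changes $F$ by at most $c_g\le c$. Then, for $x>0$,
$$\Pr[|F-\mathbb EF|\ge x]\le2\exp\left(-\frac{x^2}{2c\left(\sum_gp_gc_g+x/3\right)}\right).$$

This is Freedman's inequality [10] for the Doob martingale of $F$, whose $g$th increment has absolute value at most $c_g$ and conditional variance at most $p_gc_g^2$.

### Parameters

We prove Theorem 1 with $5\varepsilon$ in place of $\varepsilon$, and we may assume $\varepsilon\le1/5$. Put
$$\ell=\ln k,\qquad h=\ln(k/\mu)-\varepsilon\ell,\qquad \rho=k^{-\varepsilon/2},$$
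$$\zeta=\ell^{-5},\qquad \tau=\zeta^{10},\qquad\theta=\zeta^{14},\qquad T=\lceil1/(\varepsilon\tau)\rceil .$$
Thus $h\le \ell$, $\Delta(H)\le k(h-4\varepsilon\ell)$, and $T\theta=O(\zeta^4)$.

Throughout, $k$ is large in terms of $\varepsilon$ and $s$. We write $\tilde O(x)$ for a quantity of absolute value at most $\ell^Cx$. A quantity is *negligible* if its absolute value is at most $k^{-c}$. Here $C,c>0$ depend only on $\varepsilon$ and $s$, and in particular not on the round of the process. For a function $\phi$ and a set $S$, write $\phi(S)=\sum_{e\in S}\phi(e)$.

### Entries, lines and blocks

An *entry* is a pair $e=(x,i)\in V(H)\times[k]$. It represents placing $x$ in the $i$th transversal. Its set of *neighbors* is $N(e)=\{(y,i):xy\in E(H)\}$.

For a part $P$, the set $P\times[k]$ is a *block*. Its *rows* are the sets $\{x\}\times[k]$ with $x\in P$, and its *columns* are the sets $P\times\{i\}$. Rows and columns are *lines*. Let $R_e$ and $C_e$ be the row and column through $e$. If $\Lambda$ is one of them, $\Lambda_e^\perp$ denotes the other. Put
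$$M(e)=N(e)\cup R_e\cup C_e .$$
Distinct entries $e,f$ *conflict* if $f\in M(e)$, which is a symmetric relation. A conflict-free set of entries that meets every line gives a packing.

The set $N(e)$ avoids the block of $e$, has at most $\mu$ entries in any block, and spans no $K_{s,s}$ in the neighbor graph. Two blocks are *adjacent* if they contain neighboring entries. Each block is adjacent to at most $k^2\ell$ others.

If $X$ is a set of rows and $Y$ a set of columns of one block, $X\times Y$ denotes the set of entries where they cross. A *test set of order $n$* is such a set with $|X|=|Y|=n\ge1$. Lines also count as test sets of order $1$. A block has at most $2k^{2n}$ test sets of order $n$.

## 3. The invariants

A *state* consists of the following data:

- a set $I$ of accepted entries;
- for each line $\Lambda$, numbers $u(\Lambda)\in\{0\}\cup[1,\infty)$ and $\sigma(\Lambda)\in\{0,1\}$;
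- for each entry $e$, four nonnegative numbers: a rate $w(e)$, a remaining time $v(e)$, a reserve weight $a(e)$, and an exposure $A(e)$.

A line is *open* if $u>0$, *spoiled* if $\sigma=1$, and *covered* if it meets $I$. Put $b=w+a$. An entry is *active* if $w(e)>0$, and *live* if $b(e)>0$. Define
$$D(e)=\varepsilon\ell+w(N(e))+a(N(e))/\ell,$$
$$\Phi(e)=A(e)+\sum_{f\in N(e)}\left(w(f)v(f)+\frac{a(f)}{\ell}\Big[1+u(R_f)u(C_f)+\frac{\sigma(R_f)+\sigma(C_f)}{\zeta^{2}}\Big]\right),$$
$$m(e)=a(e)\,(h-\Phi(e))_+/\ell,\qquad Q_c(\Lambda)=\sum_{e\in\Lambda}w(e)(v(e)-c).$$
Note that $0\le m(e)\le a(e)$.

The state is *$t$-good* if the following six conditions hold.

**(I1)** The set $I$ is conflict-free. Each line is exactly one of open, spoiled and covered. Both lines of an active entry are open. A live entry has no neighbor in $I$.

**(I2)** If $e$ is active, then $v(e)\ge\zeta$, $\;w(e)\le u(R_e)u(C_e)\exp(A(e))/k$, and
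$$A(e)+\varepsilon\ell\tau t+v(e)D(e)\le h-1+t\theta .$$

**(I3)** If $a(e)>0$, then $a(e)=\exp(A(e))/k$ and $\Phi(e)<h$.

**(I4)** Every open line $\Lambda$ satisfies
$$\frac{1-Q_0(\Lambda)}{u(\Lambda)}\ge\zeta-t\theta,\qquad \frac{1-Q_\zeta(\Lambda)}{u(\Lambda)}\le2\zeta+t\theta .$$

**(I5)** Every test set $S$ of order $n$ satisfies
$$a(S)\le|S|/k+t\theta n,\qquad m(S)\ge2\varepsilon|S|/k-t\theta n.$$

**(I6)** Every line $\Lambda$ satisfies $\sum_{e\in\Lambda}m(e)u(\Lambda_e^\perp)\ge2\varepsilon-t\theta$.

Start with $I=\varnothing$, $u=1$, $\sigma=0$, $w=a=1/k$, $v=1-\zeta$ and $A=0$. Then $D\le h-3\varepsilon\ell+1$ and $\Phi\le h-4\varepsilon\ell+2$, so $m\ge2\varepsilon/k$. This state is $0$-good.

**Proposition 5.** If $t<T$ and a $t$-good state exists, then a $(t+1)$-good state exists.

Before proving this, we record some properties of any $t$-good state with $t\le T$. By (I1), (I2), (I4) and (I5), every line satisfies
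$$u(\Lambda)\le2/\zeta,\qquad w(\Lambda)\le1/\zeta,\qquad a(\Lambda)\le2. \tag{2}$$
A test set of order $n$ lies in a union of $n$ lines, so $a(S)\le 2n$ and $b(S)=\tilde O(n)$.

If $e$ is active, then $v(e)D(e)\le\ell$, so $v(e)\le1/\varepsilon$ and $D(e)\le\ell/\zeta$. If $a(e)>0$, then $\Phi(e)<\ell$, so $w(N(e))\le\ell/\zeta$ and $a(N(e))\le\ell^2$. In both cases $A(e)\le h$, and $\exp(h)/k=k^{-\varepsilon}/\mu$. Hence every live entry satisfies
$$b(e)\le\rho/\mu,\qquad w(M(e))\le2\ell/\zeta,\qquad b(M(e))=\tilde O(1). \tag{3}$$
In particular, for every entry $f$ and every subset $S$ of a block,
$$b(N(f)\cap S)\le\rho. \tag{4}$$

The next lemma is the only place where the excluded subgraph is used.

**Lemma 6.** If $e$ is live, then $\sum_{f\in N(e)}b(f)\,b(M(e)\cap M(f))$ is negligible.

*Proof.* Put $W=b(N(e))=\tilde O(1)$ and $\delta(f)=b(N(e)\cap N(f))$. For $f\in N(e)$, the entries $e,f$ lie in different blocks, so (4) gives $b(M(e)\cap M(f))\le\delta(f)+2\rho$.

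We bound $\sum b(f)\delta(f)$ by a weighted Kővári–Sós–Turán count. Expand $\sum_{f\in N(e)}b(f)\delta(f)^s$ as a sum over $s$-tuples from $N(e)$. A tuple of distinct entries has fewer than $s$ common neighbors in $N(e)$, so these tuples contribute at most $(s-1)\rho W^s$. Tuples with a repeated entry contribute at most $\binom s2\rho W^{s-1}\cdot W$. By Hölder's inequality,
$$\sum_{f\in N(e)}b(f)\delta(f)\le W^{1-1/s}(s^2\rho W^s)^{1/s},$$
which is negligible. ∎

## 4. One round: proof of Proposition 5

### 4.1. The random update

Put $p=\tau w$. *Pick* each entry $g$ independently with probability $1-\exp(-p(g))\le p(g)$. Only active entries can be picked. A set is *silent* if none of its entries is picked. Define
$$\xi(U)=\exp(p(U))\,\mathbf 1[U\text{ is silent}],$$
and let $\mathbb E_U$ denote expectation conditional on $U$ being silent. For every random variable $X$,
$$\mathbb E[\xi(U)X]=\mathbb E_UX,\qquad \mathbb E_U[\xi(U')X]=\exp(p(U\cap U'))\,\mathbb E_{U\cup U'}X. \tag{5}$$
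If $U$ is a line, or a subset of $M(e)$ for a live $e$, then (2) and (3) give $p(U)\le2\tau\ell/\zeta\le1/2$. In these cases $\xi(U)\le2$.

Define provisional values
$$\hat w(e)=w(e)\xi(M(e)),\qquad \hat a(e)=a(e)\xi(N(e)),$$
$$\hat u(\Lambda)=u(\Lambda)\xi(\Lambda),\qquad \hat A(e)=A(e)+p(N(e)).$$
Compute $\hat D$ from $\hat w$ and $\hat a$. For inactive $e$ put $\hat v(e)=0$. For active $e$ put
$$\hat v(e)=\frac{\gamma(e)}{\hat D(e)},\qquad\text{where}\quad \gamma(e)=\frac{v(e)-\tau}{\mathbb E_{M(e)}[1/\hat D(e)]}>0 .$$
The number $\gamma(e)$ is deterministic. Picking more entries can only decrease $\hat D(e)$, and so can only increase $\hat v(e)$. Since the picks are independent, for active $e$ and any set $U$ we have
$$\mathbb E_{U\cup M(e)}\hat v(e)\le\mathbb E_{M(e)}\hat v(e)=v(e)-\tau. \tag{6}$$
Compute $\hat\Phi$ and $\hat m$ from the hatted values and the *old* values of $\sigma$.

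A picked entry *clashes* if it conflicts with another picked entry. The new state, denoted by primes, is defined as follows.

1. Add every picked entry that does not clash to $I$. Spoil both lines of every entry that clashes.
2. Put $u'=\hat u$, $A'=\hat A$, $v'=\hat v$, and $w'(e)=\hat w(e)\mathbf 1[\hat v(e)\ge\zeta]$.
3. Let $\Phi^*$ be $\hat\Phi$ with $\sigma'$ in place of $\sigma$. Put $a'(e)=\hat a(e)\mathbf 1[\Phi^*(e)<h]$.

Then $D'\le\hat D$ and $\Phi'\le\Phi^*$. Consequently
$$m'(e)\ge \hat a(e)(h-\Phi^*(e))_+/\ell\ge\hat m(e)-\hat a(e)\big(\Phi^*(e)-\hat\Phi(e)\big)/\ell. \tag{7}$$

### 4.2. Drift, and the invariants (I1)–(I3)

**Lemma 7.** There is a negligible $\eta\ge0$ such that, for every live $e$ and every $U\subseteq M(e)$,
$$\mathbb E_U\hat D(e)\le D(e)+\eta,\qquad\mathbb E_U\hat\Phi(e)\le\Phi(e)+\eta .$$

*Proof.* For $f\in N(e)$ put
$$\kappa_f=\exp\big(2p(M(e)\cap M(f))\big)=1+O\big(b(M(e)\cap M(f))\big).$$
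Note that $f\in M(e)\cap M(f)$ and that $\xi(N(f))\xi(R_f)\xi(C_f)=\exp(p(f))\xi(M(f))$. By (5), each of
$$\hat w(f),\qquad\hat a(f),\qquad\hat a(f)\hat u(R_f)\hat u(C_f)$$
has $\mathbb E_U$-expectation at most $\kappa_f$ times its old value. By (5) and (6),
$$\mathbb E_U[\hat w(f)\hat v(f)]\le\kappa_f\,w(f)(v(f)-\tau).$$
Now sum over $f\in N(e)$. In $\hat\Phi(e)$, the terms $-\tau w(f)$ cancel the increase $\hat A(e)-A(e)=\tau w(N(e))$. In both claimed inequalities, the remaining error is $\tilde O\big(\sum_{f\in N(e)} b(f)(\kappa_f-1)\big)$. This is negligible by Lemma 6. ∎

We now check that (I1)–(I3) hold at time $t+1$ for *every* outcome.

A picked entry is active, so it does not conflict with the old $I$. An open line stays open exactly when it is silent. Otherwise it either contains a single picked entry that does not clash, and becomes covered, or all its picked entries clash, and it becomes spoiled. An entry stays live only if $N(e)$ is silent, and stays active only if $M(e)$ is silent. This gives (I1).

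Condition (I3) and the first two assertions of (I2) follow directly from the definitions. For the last assertion of (I2), Jensen's inequality and Lemma 7 give
$$v'(e)D'(e)\le\gamma(e)\le(v(e)-\tau)\,\mathbb E_{M(e)}\hat D(e)\le(v(e)-\tau)D(e)+\theta .$$
Also $A'(e)+\varepsilon\ell\tau\le A(e)+\tau D(e)$. Adding these inequalities proves (I2).

The same computation shows that $\gamma(e)\le\ell$. Hence $\hat v(e)\le1/\varepsilon$ in every outcome.

### 4.3. Concentration

For each test set $S$, each line $\Lambda$, and each $c\in\{0,\zeta\}$, consider
$$F_1=\hat a(S),\qquad F_2=\hat m(S),\qquad F_3=\sum_{e\in\Lambda}\hat m(e)\hat u(\Lambda_e^\perp),$$
$$F_4=\sum_{e\in\Lambda}w(e)\,\xi(M(e)\setminus\Lambda)\,(\hat v(e)-c).$$
We always consider $F_4$ conditionally on $\Lambda$ being silent, which is again a product measure. For $F_3$ and $F_4$ we put $S=\Lambda$. In all cases $n$ denotes the order of $S$.

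By (5), (6), (I3), and Lemma 7 with $U=N(e)$ or $U=N(e)\cup\Lambda_e^\perp$,
$$\begin{aligned}
\mathbb EF_1&=a(S),&\mathbb EF_2&\ge m(S)-\theta n/4,\\
\mathbb EF_3&\ge\sum_{e\in\Lambda}m(e)u(\Lambda_e^\perp)-\theta/4,\qquad&\mathbb E_\Lambda F_4&=Q_c(\Lambda)-p(\Lambda).
\end{aligned}\tag{8}$$

**Lemma 8.** Each $F_j$ differs from its mean by more than $\theta n/4$ with probability at most $2\exp(-nk^{\varepsilon/4})$.

*Proof.* Each statistic has the form $F=\sum_{e\in S}\beta_e\,\xi(U_e)\,Y_e$, where:

- $\beta_e=\tilde O(b(e))$ is deterministic;
- $U_e=N(e)$ for $F_1,F_2$, and $U_e\subseteq N(e)\cup\Lambda_e^\perp$ for $F_3,F_4$;
- $Y_e$ is $1$, or $(h-\hat\Phi(e))_+/\ell$, or $\hat v(e)-c$, so $|Y_e|=O(1)$.

The lines $\Lambda_e^\perp$, $e\in\Lambda$, are pairwise disjoint. Therefore every entry lies in at most $\mu$ of the sets $U_e$.

For active $g$, let $\partial_gX$ be the largest change in $X$ caused by switching whether $g$ is picked. Define
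$$b_0(f,g)=b(f)\mathbf 1[g\in M(f)],\qquad b_{j+1}(f,g)=b(f)\sum_{f'\in N(f)}b_j(f',g)\quad(j=0,1).$$
Each of $\hat w(f)$, $\hat a(f)$ and $\hat a(f)\hat u(R_f)\hat u(C_f)$ is $\tilde O(b(f))$ and depends only on the picks in $M(f)$. So $\partial_g$ of each is $\tilde O(b_0(f,g))$. Since $\gamma\le\ell$ and $\hat D\ge\varepsilon\ell$, we have $\partial_g\hat v(f)\le\partial_g\hat D(f)$. We obtain in turn
$$\begin{aligned}
b(f)\,\partial_g\hat v(f)&=\tilde O(b_1(f,g)),\\
\partial_g\big(\hat w(f)\hat v(f)\big)&=\tilde O(b_0(f,g)+b_1(f,g)),\\
b(e)\,\partial_g\hat\Phi(e)&=\tilde O(b_1(e,g)+b_2(e,g)).
\end{aligned}$$
Thus $\partial_gF=\tilde O(c_g)$, where
$$c_g=\sum_{e\in S}\big(b(e)\mathbf 1[g\in U_e]+b_1(e,g)+b_2(e,g)\big).$$

We first bound $c_g$. Its first term sums to at most $\rho$. By (3),
$$\sum_fb_0(f,g)=b(M(g))=\tilde O(1),\qquad\sum_fb_1(f,g)=\sum_{f}b_0(f,g)\,b(N(f))=\tilde O(1).$$
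By (4), for $j=0,1$,
$$\sum_{e\in S}b_{j+1}(e,g)=\sum_fb_j(f,g)\,b(N(f)\cap S)\le\rho\sum_fb_j(f,g).$$
Hence $c_g=\tilde O(\rho)$.

Next, $\sum_gp(g)b_0(f,g)=b(f)p(M(f))\le b(f)$. The recursion and (3) then give $\sum_gp(g)b_j(f,g)=\tilde O(b(f))$ for $j=1,2$. Hence $\sum_gp(g)c_g=\tilde O(b(S))=\tilde O(n)$.

Lemma 4 now bounds the probability by $2\exp(-n/(\ell^{O(1)}\rho))\le2\exp(-nk^{\varepsilon/4})$. ∎

### 4.4. The cost of clashes

For a test set $S$ of order $n$, put
$$\omega(g)=\frac{16}{\zeta^{3}\ell^{2}}\sum_{e\in S}\sum_{f\in N(e)}a(e)a(f)\big(\mathbf 1[g\in R_f]+\mathbf 1[g\in C_f]\big),\qquad Z_S=\sum_{g\text{ clashes}}\omega(g).$$
Every newly spoiled line contains an entry that clashes. Since $\hat a\le2a$ and $\hat u\le4/\zeta$, inequality (7) gives
$$m'(S)\ge F_2-Z_S,\qquad\sum_{e\in\Lambda}m'(e)u'(\Lambda_e^\perp)\ge F_3-Z_\Lambda. \tag{9}$$

**Lemma 9.** $\Pr[Z_S>\theta n/2]\le\exp(-nk^{\varepsilon/4})$.

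*Proof.* By (2) and (4), $\omega(g)\le\omega_0:=64\rho\zeta^{-3}\ell^{-2}$. Put $\nu=\sum_g\omega(g)p(g)p(M(g))$. Recall that $a(S)\le 2n$, and that $a(N(e))\le\ell^2$ whenever $a(e)>0$. Hence
$$\nu\le\frac{16}{\zeta^3\ell^2}\cdot2n\cdot\ell^2\cdot\frac{2\tau}{\zeta}\cdot\frac{2\tau\ell}{\zeta}=128\,\ell\zeta\theta n\le\frac{\theta n}{64}.$$

We use a standard decoupling argument. For a set $X$ of entries, let
$$Z^X=\sum_{g\in X}\omega(g)\,\mathbf 1[g\text{ is picked}]\,\mathbf 1[M(g)\setminus X\text{ is not silent}].$$
In every outcome, the average of $Z^X$ over all sets $X$ is at least $Z_S/4$. With $\lambda=1/(2\omega_0)$, convexity gives
$$\mathbb E\exp(\lambda Z_S/4)\le\max_X\mathbb E\exp(\lambda Z^X).$$

Fix $X$. For active $f$, put $z_f=2\lambda\sum_{g\in M(f)}\omega(g)p(g)$, and note that $z_f\le1$. We use $\exp(z)\le1+2z$ on $[0,1]$ twice, averaging first over the picks inside $X$ and then over those outside:
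$$\mathbb E\exp(\lambda Z^X)\le\mathbb E\exp\Big(\sum_{f\notin X\text{ picked}}z_f\Big)\le\exp\Big(2\sum_fp(f)z_f\Big)=\exp(4\lambda\nu).$$
Markov's inequality gives $\Pr[Z_S\ge16\nu+x]\le\exp(-x/(8\omega_0))$. Take $x=\theta n/4$. ∎

### 4.5. The invariants (I4)–(I6)

Call a block *bad* if one of the deviations in Lemmas 8 and 9 occurs for one of its test sets. A deviation of $F_4$ counts only when $\Lambda$ is silent. A block is bad with probability at most
$$\sum_{n\ge1}O(k^{2n})\exp(-nk^{\varepsilon/4})\le\exp(-k^{\varepsilon/5}).$$
This event depends only on picks in blocks at distance at most $3$. It is therefore mutually independent of all but $k^{O(1)}$ other such events. By the Local Lemma, some outcome has no bad block. Fix such an outcome.

Conditions (I5) and (I6) at time $t+1$ follow from (8), (9) and $a'\le\hat a$.

For (I4), let $\Lambda$ be a line that remains open, and put $y=p(\Lambda)\le\zeta^9$. Then $\Lambda$ is silent, so $u'(\Lambda)=\exp(y)u(\Lambda)$ and
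$$\hat Q_c:=\sum_{e\in\Lambda}\hat w(e)(\hat v(e)-c)=\exp(y)F_4 .$$
By (8) and $u(\Lambda)\ge1$,
$$\left|\frac{1-\hat Q_c}{u'(\Lambda)}-\frac{1-Q_c(\Lambda)}{u(\Lambda)}\right|=\frac{|\exp(-y)-F_4-1+Q_c(\Lambda)|}{u(\Lambda)}\le\frac{y^2}2+\frac\theta4\le\theta .$$
Passing from $\hat w$ to $w'$ removes only terms with $0\le\hat v<\zeta$. Hence $Q_0'(\Lambda)\le\hat Q_0$ and $Q'_\zeta(\Lambda)\ge\hat Q_\zeta$. This proves (I4), and with it Proposition 5. ∎

## 5. Completing the packing

By Proposition 5 there is a $T$-good state. Since $\varepsilon\ell\tau T\ge\ell$, condition (I2) shows that no entry is active. Hence (I4) gives $u(\Lambda)\ge1/(3\zeta)$ for every open line.

Call a line *free* if it is open or spoiled. Since $I$ is conflict-free, each block has equally many free rows and free columns. It remains to match them.

Call an entry $f$ *usable* if $a(f)>0$ and both its lines are free. For such $f$, the square bracket in the definition of $\Phi$ is at least $1/(9\zeta^2)$. So by (I3), every usable $e$ satisfies
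$$\sum_{f\in N(e)\text{ usable}}a(f)\le9\zeta^2\ell^2. \tag{10}$$

Consider a block with $q$ free rows. A *critical pair of order $n$* consists of a set $X$ of free rows and a set $Y$ of free columns with $|X|+|Y|=q+1$ and $\min(|X|,|Y|)=n$. The larger set omits exactly $n-1$ free lines of its kind, so there are at most $2k^{2n}$ such pairs. By Hall's theorem, a set of entries that meets $X\times Y$ for every critical pair contains a perfect matching between the free rows and the free columns.

**Lemma 10.** Every critical pair of order $n$ satisfies $a(X\times Y)\ge m(X\times Y)\ge\varepsilon^2\zeta n/4$.

*Proof.* By symmetry, assume $|X|=n$.

Suppose first that $n\ge\varepsilon\zeta k/4$. The set $X\times Y$ contains an $n\times n$ test set, so (I5) gives
$$m(X\times Y)\ge2\varepsilon n^2/k-T\theta n\ge\varepsilon^2\zeta n/4 .$$

Suppose now that $n<\varepsilon\zeta k/4$. By (I6) and (2), each row has $m$-weight at least $\varepsilon\zeta/2$ in the open columns. Exactly $n-1$ free columns lie outside $Y$. Their entries in the rows of $X$ lie in an $n\times n$ test set, so by (I5) they have total $a$-weight at most $n^2/k+T\theta n$. Since $m\le a$,
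$$m(X\times Y)\ge(\varepsilon\zeta/2-\varepsilon\zeta/4-T\theta)\,n\ge\varepsilon^2\zeta n/4 .\qquad∎$$

Put $\pi(e)=\ell^2a(e)/\zeta$ for usable $e$, and $\pi(e)=0$ otherwise. By (3), $\pi(e)\le1$. *Mark* each entry $e$ independently with probability $\pi(e)$, and *keep* the marked entries that have no marked neighbor. By (10), every usable $e$ has $\pi(N(e))\le9\zeta\ell^4\le1/2$.

Fix a critical pair of order $n$. Put $S=X\times Y$ and $\Pi=\pi(S)$, so that $\Pi\ge\varepsilon^2\ell^2n/4$ by Lemma 10. Let
$$F=\sum_{e\in S}\pi(e)\,\mathbf 1[\text{no neighbor of $e$ is marked}].$$
Then $\mathbb EF\ge\Pi/2$. Switching the mark of $g$ changes $F$ by at most $c_g=\pi(N(g)\cap S)$, and $c_g\le1$ by (4). Moreover,
$$\sum_g\pi(g)c_g=\sum_{e\in S}\pi(e)\pi(N(e))\le\Pi/2.$$
Lemma 4 gives $\Pr[F\le\Pi/4]\le2\exp(-\Pi/20)$.

The variable $F$ depends only on marks outside the block. Given those marks, the probability that no entry of $S$ is kept is at most $\exp(-F)$. So $S$ contains no kept entry with probability at most $3\exp(-\Pi/20)$.

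The probability that this happens for some critical pair in a given block is at most
$$\sum_{n\ge1}6k^{2n}\exp(-\varepsilon^2\ell^2n/80)=\exp(-\Omega(\ell^2)).$$
This event depends only on the marks in that block and in adjacent blocks, so the dependency degree is $k^{O(1)}$. By the Local Lemma, there is an outcome in which the kept entries of every block contain a perfect matching between its free rows and free columns.

Add these matchings to $I$. No two kept entries are neighbors, and by (I1) no kept entry has a neighbor in $I$. The resulting set $I^+$ is therefore conflict-free and meets every line exactly once. The sets $\{x:(x,i)\in I^+\}$, $i\in[k]$, are independent transversals that partition $V(H)$. This proves Theorem 1. ∎

## 6. Proof of Theorem 3

Notation in this section is independent of the preceding sections. Let $m$ be a large integer, and put
$$q=rm,\qquad J=\left\lfloor\frac{2\ln(\mathrm eq/2)}{\ln(r/(4\mathrm e))}\right\rfloor+1 .$$
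We let $N\to\infty$ with $m$ fixed. Let $G_0$ be the disjoint union of $N$ complete $r$-partite graphs with parts of size $m$. Let $G_1$ be the union of $J$ independent, uniformly random copies of $G_0$ on a common set of $qN$ vertices. Then $\Delta(G_1)\le qJ$.

*Independent sets.* The independence polynomial of one component of $G_0$, evaluated at $1/m$, is at most $r(1+1/m)^m\le r\mathrm e$. So $G_0$ has at most $(r\mathrm e)^Nm^{2N}$ independent sets of size $2N$. Since $\binom{qN}{2N}\ge(q/2)^{2N}$, a fixed set of size $2N$ is independent in one random copy with probability at most $(4\mathrm e/r)^N$. The expected number of independent sets of size $2N$ in $G_1$ is thus at most
$$\big[(\mathrm eq/2)^2(4\mathrm e/r)^J\big]^N,$$
which tends to $0$ by the choice of $J$.

*Cliques.* Label each edge of $G_1$ by one copy containing it. Call a triangle *mixed* if its labels are not all equal. A given pair is an edge of a given copy with probability $O(1/N)$. A given two-edge path lies in a given copy with probability $O(1/N^2)$. Hence each triple is a mixed triangle with probability $O_{q,J}(N^{-3})$, and the expected number of mixed triangles is $O_{q,J}(1)$.

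For large $N$ there is therefore an outcome with $\alpha(G_1)<2N$ and at most $N$ mixed triangles. Delete one vertex from each mixed triangle to obtain $G$. All edges of any clique of $G$ have the same label, so $G$ is $K_{r+1}$-free. Also $|V(G)|/\alpha(G)\ge(q-1)/2$.

Finally let $m\to\infty$. Then $\Delta=\Delta(G)\to\infty$, because $\chi(G)\to\infty$. Since $\Delta\le qJ$,
$$\frac{\Delta}{\ln\Delta}\le\frac{qJ}{\ln(qJ)}=\frac{(2+o(1))\,q}{\ln(r/(4\mathrm e))}.$$
Comparing the last two bounds proves the theorem. ∎
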